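\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Extending homeomorphism groups from the boundary]{Extending homeomorphism groups from the boundary: rigidity in dimension three and flexibility above}
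\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ghys asked when the transformation group of the boundary of a compact manifold extends, as a group, to the interior. For homeomorphisms, coning solves this problem for the ball. We prove that the ball is the only solution among orientable $3$-manifolds, and that there are infinitely many other solutions in every dimension at least four. In dimension four the new solutions come from Anosov flows. They include simply connected manifolds with hyperbolic boundary, and they realize every finitely presented fundamental group.
\end{abstract}
\maketitle

\section{Introduction}

A homeomorphism of a sphere extends to the ball by coning, and the cone of a composition is the composition of the cones. The subject of this paper is whether any other manifold admits such a rule. This is the topological form of a question of Ghys.

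\begin{quest}[after \cite{Ghys}]\label{q:ghys}
For which compact manifolds $W$ does the restriction map $\Homeo_0(W)\to\Homeo_0(\partial W)$ have a group-theoretic section?
\end{quest}

The subscript denotes the identity component. We call $W$ \emph{extendable} if a section exists. Each single element of $\Homeo_0(\partial W)$ extends over a collar, so the whole difficulty is to preserve relations. Throughout, $W$ is smooth, compact, connected and orientable, has nonempty boundary, and has dimension at least three.

Ghys posed the question for diffeomorphisms, and answered it negatively for balls. Mann and Nariman \cite{MN1,MN2} studied extensions by homeomorphisms to $3$-manifolds with torus boundary, using the two Euler classes of the torus as obstructions. They pointed out that their methods do not reach higher genus, where $\Diff_0$ is contractible and torsion free. Chen and Mann \cite{CM} showed that there is never a continuous section in class $C^r$, $r\geq 1$. For homeomorphisms and connected boundary, they proved that only the ball is extendable, \emph{provided} that $\pi_1(\partial W)$ has no nontrivial action on an interval; their Section 6 gives a more general form of this criterion. The proviso fails for handlebodies of positive genus and, in every dimension, whenever $b_1(\partial W)>0$.

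To our knowledge, no extendable manifold of dimension at least three other than the ball was known, and it is natural to guess that there is none. We show that this guess is right in dimension three and wrong in every higher dimension.

\begin{thm}\label{thm:three}
A compact connected orientable $3$-manifold $M$ with nonempty boundary is extendable if and only if it is a ball. If $M$ is not a ball, then even the action of $\Diff_0(\partial M)$ does not extend to a continuous action on $M$ by homeomorphisms.
\end{thm}

The new case is that of genus at least two. It follows from an obstruction valid in all dimensions. The \emph{track} of an isotopy $g_t$ at a point $q$ is the path $t\mapsto g_t(q)$.

\begin{thm}\label{thm:obstruction}
Suppose that $W$ is extendable. Let $N$ be a component of $\partial W$, and let $\iota\colon\pi_1(N)\to\pi_1(W)$ be induced by inclusion.
\begin{enumerate}
\item The map $H^1(W;\bR)\to H^1(N;\bR)$ has rank at most one. The same holds for each finite cover of $W$ and each component of its boundary.
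\item The track of every loop in $\Homeo_0(N)$ lies in the kernel of $\iota$.
\item The map $\iota$ factors through a bi-orderable quotient of $\pi_1(N)$. In particular, $\iota$ is trivial if $b_1(N)=0$.
\end{enumerate}
\end{thm}

The borderline case of rank one does occur, and it gives the first new solutions.

\begin{thm}\label{thm:circle}
Let $W$ be a smooth bundle over the circle with compact contractible fiber, with $\dim W\geq5$. Then $W$ is extendable if and only if the track of every loop in $\Homeo_0(\partial W)$ has degree zero over the circle. In each dimension at least five, infinitely many such $W$ are extendable.
\end{thm}

The same construction gives a partial converse to the obstruction of Mann and Nariman. They proved that an action on $T^2$ with rationally independent Euler classes extends to no orientable $3$-manifold bounded by $T^2$, except possibly a solid torus \cite[Theorem 1.3]{MN1}.

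\begin{cor}\label{cor:torus}
Let $\rho\colon\Gamma\to\Homeo_0(T^2)$ have Euler classes $e_1,e_2\in H^2(\Gamma;\bZ)$. If $ae_1+be_2=0$ for some coprime integers $a,b$, then $\rho$ extends to an action by homeomorphisms on a solid torus. This applies to every $\rho$ when $H^2(\Gamma;\bZ)$ is cyclic, for instance when $\Gamma=\bZ^2$.
\end{cor}

In dimension four we find a much larger supply of solutions. An Anosov flow on a $3$-manifold is \emph{$\bR$-covered} if the leaf space of its weak stable foliation, lifted to the universal cover, is a line.

\begin{thm}\label{thm:anosov}
Let $N$ be a closed orientable $3$-manifold with one of the following flows:
\begin{enumerate}
\item[(S)] the suspension flow of a matrix in $\mathrm{SL}_2(\bZ)$ of trace greater than $2$;
\item[(H)] an $\bR$-covered Anosov flow with orientable weak foliations, where $N$ is hyperbolic.
\end{enumerate}
Write $N=V\cup E$, where $V$ is a tubular neighborhood of a nonempty link of periodic orbits and $E$ is its exterior. Suppose that $E$ embeds in the sphere, say $S^3=V'\cup E$. Then for every compact orientable $4$-manifold $P$ bounded by $V\cup_{\partial E}V'$ and without closed components, the manifold $W=B^4\cup_{V'}P$, whose boundary is $N$, is extendable.
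\end{thm}

Two flows are \emph{almost equivalent} if they become orbit equivalent after finitely many periodic orbits are removed from each. Let $X_k$ be the simply connected $4$-manifold obtained by attaching a $2$-handle to $B^4$ along the figure-eight knot with framing $k$.

\begin{cor}\label{cor:examples}
Let $X$ be any closed connected orientable $4$-manifold.
\begin{enumerate}
\item If $k=0$ or $|k|\geq5$, then $X_k\#X$ is extendable. In particular, every finitely presented group is the fundamental group of an extendable $4$-manifold bounded by the hyperbolic manifold $\partial X_5$.
\item Suppose that $N$ is as in \textup{(S)}, or is as in \textup{(H)} with a flow almost equivalent to one in \textup{(S)}. Then $N$ bounds a manifold $W$, independent of $X$, such that $W\#X$ is extendable.
\end{enumerate}
\end{cor}

By contrast, $X_k$ is not extendable for $1\leq|k|\leq3$; see Remark \ref{rem:small}. The Christy--Fried--Ghys conjecture predicts that the almost equivalence in (2) is automatic. See \cite{BST} for recent work on this conjecture, which we do not use.

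Our starting point is the structure theory of Chen and Mann. It shows that an extension is, near the boundary, an action on a bundle of rays over $\partial W$. Far out on a ray, the group must move points less and less. In Section \ref{sec:obstruction} we deduce that the ray has only one asymptotic direction in homology, by an argument in the spirit of H\"older's theorem on free actions on the line. In Sections \ref{sec:spiral} and \ref{sec:anosov} we go the other way. We take the action on a flat bundle of rays, as in \cite{CM}, and embed this bundle so that its leaves spiral inwards while bounded pieces of leaves shrink to points. The picture resembles a Reeb component, and also the mapping swirls of Ancel and Guilbault \cite{AG}. Compactifying by slowly varying functions is the idea behind the Higson compactification \cite{Roe}.

\paragraph{Further questions}
We do not classify extendable manifolds in dimension four or more. Our results leave the following cases open.

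\begin{problem}
Is there a contractible extendable manifold other than a ball? Does every hyperbolic rational homology $3$-sphere with left-orderable fundamental group bound an extendable manifold?
\end{problem}

The proof of Theorem \ref{thm:three} uses the whole group, so it does not settle the $C^0$ version of a bordism problem of \cite{MN1}.

\begin{problem}
For a closed surface $\Sigma$ of genus at least two, is there a finitely generated subgroup of $\Homeo_0(\Sigma)$ that extends to no compact $3$-manifold bounded by $\Sigma$?
\end{problem}

\section{Obstructions and a proof in dimension three}\label{sec:obstruction}

We will use Mann's theorem that every homomorphism from $\Homeo_0(N)$, with $N$ compact, to a separable topological group is continuous \cite{Mann}. In particular, any action of $\Homeo_0(\partial W)$ on $W$ that extends the boundary action is continuous, and defines a section as in Question \ref{q:ghys}.

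In this section $\dim W=n+1\geq3$, $N$ is a component of $\partial W$, and $G$ is either $\Diff_0(N)$ or $\Homeo_0(N)$. We assume that $G$ acts continuously on $W$, tautologically on $N$ and trivially on the other boundary components. Fix a Riemannian metric on $W$ and a base point $q\in N$. Let $F\subset W$ be the set of global fixed points.

\subsection{A ray from the boundary to the fixed set}
We need the following form of the Orbit Classification Theorem of Chen and Mann.

\begin{thm}[\cite{CM}]\label{thm:CM}
Suppose that $G$ acts continuously by homeomorphisms on a smooth manifold. For each point $x$ there is a finite set $A\subset N$, preserved by the stabilizer $G_x$, such that $G_x$ contains the time-one map of every isotopy in $G$ compactly supported in $N\setminus A$. If $G=\Homeo_0(N)$, then $G_x$ contains the identity component of the stabilizer of $A$.
\end{thm}

The next lemma is essentially the codimension one case of their structure theorems. We give the argument because we need it for both groups.

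\begin{lem}\label{lem:ray}
There is an equivariant bundle projection $p\colon W\setminus F\to N$ which is the identity on $N$. The component $Y$ of $p^{-1}(q)$ containing $q$ is homeomorphic to $[0,\infty)$. For each compact set $C\subset G$,
\begin{equation}\label{eq:shrink}
\sup_{g\in C}d(gy,y)\longrightarrow0\qquad\text{as }y\to\infty\text{ in }Y.
\end{equation}
\end{lem}

\begin{proof}
Attach an open external collar to $W$, with the product action, and apply Theorem \ref{thm:CM} to a point $x$ that is not fixed. The set $A$ is nonempty by fragmentation. Moving the points of $A$ independently gives a continuous injection of a ball of dimension $n|A|$ into the orbit of $x$. Thus $n|A|\leq n+1$, and $A$ is a single point $p(x)$. It is the only point of $N$ fixed by $G_x$, so $p$ is equivariant.

Suppose that $x_i\to x$ and $p(x_i)\to q'\neq p(x)$. Choose an isotopy supported in a small ball about $p(x)$, away from $q'$, whose time-one map $g$ moves $p(x)$. Then $g$ fixes $x_i$ for large $i$. So it fixes $x$, and hence $p(x)$, a contradiction. Therefore $p$ is continuous.

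Choose a continuous family $g_v\in G$, for $v$ in an open ball $U$ about $q$, with $g_v(q)=v$. Then $(v,y)\mapsto g_vy$ trivializes $p$ over $U$. The fiber is thus a Cartesian factor of a manifold, and so is a one-dimensional homology manifold. Such a space is a $1$-manifold \cite[\S V.16]{Bredon}. After the external collar is removed, the fiber has exactly one boundary point, namely $q$. Hence $Y$ is a ray.

Since $Y$ is closed in $W\setminus F$, the distance from $y$ to $F$ tends to zero as $y\to\infty$. Now \eqref{eq:shrink} follows from uniform continuity of the action on $C\times W$.
\end{proof}

The stabilizer $G_q$ acts on $Y$ by increasing homeomorphisms. Lift the inclusion of $Y$ to a map $c\colon Y\to\widetilde W$ into the universal cover. Identify $\pi_1(W,q)$ with the deck group using the point $c(q)$.

\begin{lem}\label{lem:almost}
Let $\gamma\in\pi_1(N,q)$. Choose an isotopy $g_t$ in $G$, starting at the identity, whose track at $q$ represents $\gamma^{-1}$. Put $h_\gamma=g_1|_Y$. Then
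\begin{equation}\label{eq:almost}
d\bigl(c(h_\gamma y),\,\iota(\gamma)c(y)\bigr)\longrightarrow0\qquad\text{as }y\to\infty.
\end{equation}
If $G=\Homeo_0(N)$, then $h_\gamma$ depends only on $\gamma$, and $\gamma\mapsto h_\gamma$ is a homomorphism.
\end{lem}

\begin{proof}
Lift the isotopy of $W$ to an isotopy $\tilde g_t$ of $\widetilde W$ starting at the identity. The maps $c\circ h_\gamma$ and $\iota(\gamma)\circ\tilde g_1\circ c$ lift the same map $Y\to W$ and agree at $q$, so they are equal. By \eqref{eq:shrink}, the track of $g_t$ at $y$ has diameter tending to zero. Hence $d(\tilde g_1c(y),c(y))\to0$, which gives \eqref{eq:almost}.

The rule $\gamma\mapsto[g_1]$ is the point pushing homomorphism $\pi_1(N,q)\to\pi_0(G_q)$. For $G=\Homeo_0(N)$, the identity component of $G_q$ acts trivially on $Y$ by Theorem \ref{thm:CM}. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}
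The proofs of (1) and (2) apply to both choices of $G$.

\medskip\noindent\emph{Part} (1). Let $\Pi\subset\pi_1(W)$ have finite index, and let $\psi\colon\Pi\to\bR^2$ be a homomorphism. We must show that $\psi(\Pi\cap\operatorname{im}\iota)$ lies in a line. Using a partition of unity, choose a continuous map $f\colon\widetilde W\to\bR^2$ with $f(\delta x)=f(x)+\psi(\delta)$ for $\delta\in\Pi$. It is uniformly continuous, because $\Pi$ acts cocompactly. Put $v=f\circ c$.

Suppose that $\iota(\gamma)\in\Pi$ and $w=\psi(\iota(\gamma))\neq0$. Put $h=h_\gamma$. By \eqref{eq:almost},
\[
v(hy)-v(y)\longrightarrow w\qquad\text{as }y\to\infty.
\]
So $h$ has no fixed points far out on $Y$. After replacing $(h,w)$ by $(h^{-1},-w)$ if necessary, we have $hy>y$ for all $y\geq y_0$. The intervals $h^j[y_0,hy_0]$, $j\geq0$, then cover $[y_0,\infty)$. Summing the displayed limit along orbits gives
\[
v(h^jy)=jw+o(j),\qquad\text{uniformly for }y\in[y_0,hy_0].
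\]
It follows that $v(y)/|v(y)|\to w/|w|$ as $y\to\infty$. The left side does not involve $\gamma$. Hence the line $\bR w$ is independent of $\gamma$, as required.

\medskip\noindent\emph{Part} (2). Nontrivial deck transformations move every point of $\widetilde W$ by at least some fixed positive amount. So \eqref{eq:almost} shows that $\iota(\gamma)=1$ whenever $h_\gamma$ has an unbounded set of fixed points. If $\gamma$ is the track of a loop in $G$, we can take $h_\gamma$ to be the identity.

\medskip\noindent\emph{Part} (3). Here $G=\Homeo_0(N)$. Let $K\subset\pi_1(N)$ be generated by the elements $\delta$ for which $h_\delta$ has an unbounded set of fixed points. It is a normal subgroup, and we have just seen that $\iota(K)=1$. Call $\gamma\notin K$ \emph{positive} if $h_\gamma y>y$ for all large $y$. For each $\gamma\notin K$, exactly one of $\gamma$ and $\gamma^{-1}$ is positive.

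If $\gamma$ is positive and $\delta$ is one of the generators of $K$, then $h_{\gamma\delta}$ agrees with $h_\gamma$ on an unbounded set. So $\gamma\delta$ is positive. Positivity therefore descends to the nontrivial elements of $\pi_1(N)/K$. It is preserved by products and by conjugation, so it defines a bi-invariant order. The final assertion holds because a nontrivial finitely generated bi-orderable group surjects onto $\bZ$. \qed

\subsection{The three-dimensional case}
To handle sphere boundary we use one more observation, of the kind used in \cite{CM}.

\begin{lem}\label{lem:cone}
Let $K$ be either $G$ or a compact Lie subgroup of $G$ acting transitively on $N$. If $K_q$ acts trivially on $Y$, then $W$ is contractible. If moreover $N=S^2$, then $W$ is a ball.
\end{lem}

\begin{proof}
The map $(kq,y)\mapsto ky$ identifies $N\times Y$ with an open collar of $N$ in $W$. There is a compact set $C\subset K$ with $Cq=N$. So by \eqref{eq:shrink}, the slice $N_y=N\times\{y\}$ has diameter tending to zero. For large $y$ it lies in the interior of a coordinate ball or half-ball, where it bounds a compact region $R$ disjoint from $\partial W$. The set $W\setminus N_y$ has two components, and one of them is $N\times[0,y)$. Hence $R=W\setminus(N\times[0,y))$. The inclusion $R\to W$ is therefore both a homotopy equivalence and nullhomotopic. If $N=S^2$, then $R$ is a ball by the Schoenflies theorem for bicollared spheres, and so is $W$.
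\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The ball is extendable by coning. If $M$ is extendable, then the action is continuous by \cite{Mann}. So it suffices to assume that $G=\Diff_0(N)$ acts continuously as above, for a component $N$ of $\partial M$, and to show that $M$ is a ball.

Let $g$ be the genus of $N$. The kernel of $H_1(N;\bR)\to H_1(M;\bR)$ is isotropic for the intersection form. Hence $H^1(M;\bR)\to H^1(N;\bR)$ has rank at least $g$, and part (1) gives $g\leq1$. If $g=1$, then every element of $\pi_1(N)$ is the track of a loop of translations. By part (2) the rank is then zero, a contradiction. So $N=S^2$. The compact group $\SO(2)$ acts trivially on the ray $Y$, and Lemma \ref{lem:cone} applies with $K=\SO(3)$.
\end{proof}

\begin{rem}\label{rem:small}
For $1\leq|k|\leq3$, the manifold $N=\partial X_k$ is Seifert fibered over a sphere with three cone points \cite{Thurston}. The fiber is the track of a loop of homeomorphisms, and the quotient of $\pi_1(N)$ by the fiber is generated by torsion. So for $G=\Homeo_0(N)$ the homomorphism $\gamma\mapsto h_\gamma$ is trivial. Since $X_k\simeq S^2$, Lemma \ref{lem:cone} shows that $X_k$ is not extendable.
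\end{rem}

\section{Spiralling collars and a proof for bundles over the circle}\label{sec:spiral}

\subsection{The construction}
Let $N$ be a closed connected manifold, and let $\hat N\to N$ be a regular cover with deck group $\Lambda$. Suppose that $\Lambda$ acts on $\bR$ by increasing homeomorphisms, and that $\sigma\colon\hat N\to\bR$ is continuous and equivariant.

\begin{defn}
A \emph{regulating isotopy} is a continuous family $(\Phi_s)_{s\in\bR}$ of homeomorphisms of $\hat N$, commuting with $\Lambda$ and with $\Phi_0=\mathrm{id}$, such that for each $x$ the map $s\mapsto\sigma(\Phi_sx)$ is an increasing homeomorphism of $\bR$.
\end{defn}

Fix a regulating isotopy. Let $\Gamma$ be a group acting on $\hat N$ and commuting with $\Lambda$. It acts on the flat bundle of rays
\[
\Omega=\bigl(\hat N\times[-\infty,\infty)\bigr)/\Lambda
\]
by $g[x,t]=[gx,t]$. This extends the action of $\Gamma$ on $\partial\Omega=N$.

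We now introduce a second set of coordinates. For an interior point $[x,t]$, define $s\in\bR$ by $\sigma(\Phi_sx)=t$, and let $y\in N$ be the image of $\Phi_sx$. Then $(y,s)$ is a homeomorphism from the interior of $\Omega$ onto $N\times\bR$. Its inverse is $(y,s)\mapsto[\Phi_s^{-1}\hat y,\sigma(\hat y)]$, where $\hat y$ is any lift of $y$. For each $s_0$, the set $\partial\Omega\cup\{s\leq s_0\}$ is an interval bundle over $N$ with a section in its boundary, so it is a collar. A sequence leaves every compact subset of $\Omega$ exactly when $s\to+\infty$.

Call a map $u$ from $\{s\geq s_0\}$ to a compact metric space \emph{slow} if, for each $g\in\Gamma$,
\[
d\bigl(u(g\omega),u(\omega)\bigr)\longrightarrow0\qquad\text{as }s(\omega)\to\infty.
\]

\begin{lem}\label{lem:cylinder}
Let $u_0\colon N\to Z$ be a continuous surjection onto a compact metric space. Let $(\Psi_s)_{s\geq s_0}$ be an isotopy of $N$ starting at the identity. If $u(y,s)=u_0(\Psi_s^{-1}y)$ is slow, then the action of $\Gamma$ on $N$ extends to the mapping cylinder of $u_0$, fixing $Z$ pointwise.
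\end{lem}

\begin{proof}
Use the coordinates $(\Psi_s^{-1}y,s)$ on $\{s\geq s_0\}$, together with the collar, to identify $\Omega$ with the complement of $Z$ in the mapping cylinder. This can be done by the identity on the boundary, since $\Phi_{s_0}$ is isotopic to the identity. A sequence $\omega_i\in\Omega$ then converges to $z\in Z$ if and only if $s(\omega_i)\to\infty$ and $u(\omega_i)\to z$. Each $g\in\Gamma$ preserves the first condition because it is a homeomorphism of $\Omega$. It preserves the second by slowness. So $g$ extends continuously by the identity on $Z$.
\end{proof}

By lifting isotopies, $\Homeo_0(N)$ acts on $\hat N$, commuting with $\Lambda$, provided that the tracks of all loops in $\Homeo_0(N)$ map trivially to $\Lambda$. These tracks are central in $\pi_1(N)$ \cite{Gottlieb}.

\subsection{Bundles over the circle}
In the simplest case, the slow map can be taken to be invariant.

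\begin{prop}\label{prop:fibered}
Let $f\colon N\to S^1$ be a smooth bundle with closed connected fiber. Suppose that an action of $\Gamma$ on $N$ lifts to an action on the associated infinite cyclic cover, commuting with the deck group. Then the action extends to the mapping cylinder of $f$.
\end{prop}

\begin{proof}
Let $\sigma$ be a lift of $f$, and let $\Phi$ be the lift of a flow covering the unit speed rotation of $S^1=\bR/\bZ$. The map $u[x,t]=t\bmod1$ is $\Gamma$-invariant. In the second set of coordinates it is $u(y,s)=f(y)$. Apply Lemma \ref{lem:cylinder} with $\Psi_s=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
Let $f\colon T^2\to S^1$ be the linear fibration with coefficients $(a,b)$. The lifts of the elements of $\Homeo_0(T^2)$ to the associated cyclic cover form a central extension by $\bZ$. Its pullback to $\Gamma$ has class $ae_1+be_2=0$, so $\rho$ lifts. The mapping cylinder of $f$ is a solid torus. For the last sentence, note that every homomorphism from $\bZ^2$ to a cyclic group kills a primitive vector.
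\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
The condition is necessary by Theorem \ref{thm:obstruction}(2), since $\pi_1(W)=\pi_1(S^1)$. Assume that it holds. Let $T$ be the fiber of $W$, and put $\Sigma=\partial T$ and $N=\partial W$. By Proposition \ref{prop:fibered}, the action of $\Homeo_0(N)$ extends to the mapping cylinder $W'$ of $N\to S^1$.

The space $W'$ is a bundle over the circle whose fiber is the cone on $\Sigma$. Since $T$ is contractible, $\Sigma$ is a homology sphere. The double suspension theorem of Cannon and Edwards \cite{Cannon} says that the open cone on a homology sphere, multiplied by $\bR$, is a topological manifold. So $W'$ is a topological manifold with boundary.

Collapsing the complement of an open collar in each fiber of $W$ gives a map $W\to W'$. Its point preimages are points or copies of $T$, so it is cell-like. By Siebenmann's theorem \cite{Siebenmann}, a proper cell-like map between manifolds without boundary of dimension at least five can be approximated by homeomorphisms, with any positive continuous error function. Apply this to the interiors, with error tending to zero at the boundary. We obtain a homeomorphism $W\cong W'$ which is the identity on $N$. So $W$ is extendable.

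It remains to give examples. Suppose that the monodromy has infinite order in $\mathrm{Out}(\pi_1\Sigma)$. Then every central element of $\pi_1(N)=\pi_1(\Sigma)\rtimes\bZ$ has degree zero, so the condition holds.

For each $n\geq4$ there is a compact contractible smooth $n$-manifold $T_0$ with $A=\pi_1(\partial T_0)\neq1$ \cite{Mazur,Kervaire}. Let $T_1$ be the boundary connected sum of $j\geq2$ copies of $T_0$, and let $T=T_1\natural T_0$. The group $B=\pi_1(\partial T_1)$ is a free product of $j$ copies of $A$. It has trivial center and contains an element $b$ of infinite order.

Take an isotopy of $T_1$ that slides the attaching disc of $T_0$ around $b$ and returns it by the identity. Its final map extends by the identity over $T_0$. We obtain a diffeomorphism of $T$ that acts on $\pi_1(\Sigma)=B*A$ as conjugation by $b^{\pm1}$ on $B$ and as the identity on $A$. Suppose that its $m$-th power is conjugation by $c$. Then $c$ centralizes $A$, so $c\in A$. Also $c^{-1}b^{\pm m}$ centralizes $B$, so $c=b^{\pm m}$. Hence $m=0$, and the mapping torus is extendable. The commutator subgroup of $\pi_1(N)$ is $B*A$, so by Grushko's theorem different values of $j$ give different manifolds.
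\end{proof}

\section{Proof of Theorem \ref{thm:anosov}}\label{sec:anosov}

Let $N$ be as in Theorem \ref{thm:anosov}. In both cases $\pi=\pi_1(N)$ has trivial center. So $\Gamma=\Homeo_0(N)$ acts on the universal cover $\tilde N$, commuting with $\pi$, and each element moves points a bounded distance. We apply Section \ref{sec:spiral} with $\hat N=\tilde N$, taking $\sigma\colon\tilde N\to\bR$ to be the projection to the leaf space of a weak foliation.

The plan is to let $V$ spread out along the leaves containing the periodic orbits, and become very thin across them, as $s\to\infty$. We will arrange that all three coordinates on $V$ vary slowly. The angular coordinate requires geometric input, and we treat it first. The other two come from a compactness argument.

\subsection{Slow angles}
A periodic orbit lies in an annular leaf $\lambda=\sigma^{-1}(t_0)/\langle\gamma\rangle$, where $\langle\gamma\rangle$ is the stabilizer of $t_0$ in $\pi$. Distinct periodic orbits lie in distinct leaves. Put $L=\tilde N/\langle\gamma\rangle$. Given a regulating isotopy, each $x\in L$ can be written uniquely as $\Phi_\tau^{-1}(p)$ with $p\in\lambda$ and $\tau\in\bR$. This gives a homeomorphism $(p,\tau)\colon L\to\lambda\times\bR$.

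\begin{defn}
A \emph{slow angle} for the orbit is a continuous family of homeomorphisms $(\theta_\tau,\xi_\tau)\colon\lambda\to S^1\times\bR$, for $\tau\in\bR$, with the following property. The oscillation of the function $\theta(x)=\theta_{\tau(x)}(p(x))$ on the unit ball about $x$ tends to zero as $\tau(x)\to\infty$.
\end{defn}

We also write $\xi(x)=\xi_{\tau(x)}(p(x))$. It suffices to construct the family for large $\tau$, since it can be taken constant before that.

\begin{prop}\label{prop:angle}
There is a regulating isotopy for which every periodic orbit has a slow angle.
\end{prop}

In the hyperbolic case we will construct the family at integer times, and interpolate using the next lemma.

\begin{lem}\label{lem:annulus}
Let $h$ be an orientation preserving homeomorphism of $S^1\times\bR$ that changes the first coordinate by less than $\epsilon<1/100$. Then $h$ is isotopic to the identity through homeomorphisms that change the first coordinate by at most $10\epsilon$.
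\end{lem}

\begin{proof}
Choose vertical lines whose spacing is between $3\epsilon$ and $4\epsilon$. The image of each line lies in the interior of the strip of half-width $\epsilon$ about it, and joins the two ends of this strip. Adding the two ends turns the strip into a closed disc. By the Schoenflies theorem and the Alexander trick, an isotopy supported in the strip returns the image to the original line, pointwise. After this is done for all the lines, the homeomorphism preserves each strip between consecutive lines and fixes its boundary. The Alexander trick in these strips completes the isotopy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:angle}]
\noindent{\bf Case (S).} Here $\tilde N=\bR^3$ with the metric
\[
e^{-2z}dx_1^2+e^{2z}dx_2^2+dz^2.
\]
The deck transformations have the form
\[
(x_1,x_2,z)\mapsto(\mu^jx_1+v_1,\ \mu^{-j}x_2+v_2,\ z+j\log\mu),
\]
where $\mu>1$ is an eigenvalue of the matrix. The orbits are the vertical lines. Take $\sigma=x_1$ and $\Phi_s(x_1,x_2,z)=(x_1+se^z,x_2,z)$, which is a regulating isotopy.

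Given a periodic orbit, translate the coordinates so that it lifts to $x_1=x_2=0$. Then $\gamma$ has the form above with $v_1=v_2=0$ and $j>0$. We have $p=(0,x_2,z)$ and $\tau=-x_1e^{-z}$. For $\tau\geq1$ put
\[
\theta_\tau(p)=\frac{z+\log\tau}{j\log\mu}\bmod1,\qquad\xi_\tau(p)=x_2e^z.
\]
These are coordinates on $\lambda$. As a function on $L$, we have $\theta=\log(-x_1)/(j\log\mu)$, and the gradient of $\log(-x_1)$ has norm $1/\tau$. So this is a slow angle.

\medskip\noindent{\bf Case (H).} We use four known facts.
\begin{enumerate}
\item[(a)] An $\bR$-covered Anosov flow that is not a suspension is skew. In particular, $\sigma$ can be normalized so that the action of $\pi$ on $\bR$ commutes with $t\mapsto t+1$ \cite{Barbot,Fenley1}.
\item[(b)] A co-oriented $\bR$-covered foliation of a closed hyperbolic $3$-manifold has a positively transverse flow $\varphi$ such that, in $\tilde N$, every orbit meets every leaf exactly once \cite{Calegari,Fenley2}.
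\item[(c)] There is a continuous leafwise metric on $N$ for which every leaf is hyperbolic \cite{Candel}.
\item[(d)] Two points of the same leaf of $\tilde N$ that are a bounded distance apart in $\tilde N$ are a bounded distance apart in the leaf \cite[\S2.2]{Calegari}.
\end{enumerate}

Define $T(x)>0$ by $\sigma(\varphi_{T(x)}x)=\sigma(x)+1$. By (a), this function is $\pi$-invariant, and hence bounded. Put $\zeta_r(x)=\varphi_{rT(x)}x$ for $0\leq r\leq1$, and $\zeta=\zeta_1$. In the time coordinate on an orbit of $\varphi$, the map $\zeta_r$ is a convex combination of two increasing homeomorphisms. So each $\zeta_r$ is a homeomorphism. The formula $\Phi_{k+r}=\zeta_r\zeta^k$, for $k\in\bZ$, defines a regulating isotopy.

Fix a periodic orbit, with $t_0$ and $\gamma$ as above. Below, ``bounded'' means bounded independently of $k$ and of the points involved, and $o(1)$ is uniform in these points as $k\to\infty$.

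By (a) and (c), the leaf $\lambda_k=\sigma^{-1}(t_0-k)$ is a $\gamma$-invariant hyperbolic plane. Since $N$ is compact, the displacement of $\gamma$ on it is bounded away from zero. So $\gamma$ has an axis $\alpha_k\subset\lambda_k$, which we orient in the direction of translation. For $w\in\lambda_k$, let $R_k(w)$ be the negative ray of $\alpha_k$ that ends at the orthogonal projection of $w$.

The map $\zeta^{-1}\colon\lambda_k\to\lambda_{k+1}$ commutes with $\gamma$ and moves points a bounded distance in $\tilde N$. By (d), it is a quasi-isometry with constants independent of $k$. By the Morse lemma, it carries $\alpha_k$ to within bounded distance of $\alpha_{k+1}$, and it commutes with the orthogonal projections up to bounded error. Therefore $R_k(w)$ and $R_{k+1}(\zeta^{-1}w)$ are at bounded Hausdorff distance in $\tilde N$. So are $R_k(w)$ and $R_k(w')$, if $w$ and $w'$ are a bounded distance apart in $\lambda_k$.

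Now use the hyperbolic metric on $\tilde N=\bH^3$. Let $f\colon\bH^3\to\bR$ be the orthogonal projection to the axis of $\gamma$ in $\bH^3$, scaled so that $f(\gamma x)=f(x)+1$. The gradient of $f$ tends to zero with the distance from this axis. Each bounded neighborhood of the axis is compact modulo $\gamma$, and $\gamma$ fixes $t_0+\bZ$, so $\sigma$ is bounded on such a neighborhood. Hence the distance from $\lambda_k$ to the axis tends to infinity. It follows that $f$ has oscillation $o(1)$ on balls of bounded radius centered on $\lambda_k$.

Define $\vartheta_k(w)$ to be the maximum of $f$ on $R_k(w)$. This is a continuous nondecreasing function of the projection of $w$ to $\alpha_k$, and $\vartheta_k(\gamma w)=\vartheta_k(w)+1$. The bounds on Hausdorff distance give
\begin{equation}\label{eq:theta}
\vartheta_{k+1}(\zeta^{-1}w)-\vartheta_k(w)=o(1),\qquad\vartheta_k(w')-\vartheta_k(w)=o(1)
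\end{equation}
for $w,w'\in\lambda_k$ a bounded distance apart. Perturb $\vartheta_k$ equivariantly by less than $1/k$, so that it becomes a strictly increasing function of the projection. The estimates \eqref{eq:theta} still hold.

For $p\in\lambda_0$ put $\theta_k(p)=\vartheta_k(\zeta^{-k}p)$. Let $\xi_k(p)$ be the signed distance in $\lambda_k$ from $\zeta^{-k}p$ to $\alpha_k$. Then $(\theta_k,\xi_k)$ induces a homeomorphism $\lambda\to S^1\times\bR$, and we choose the signs so that all of these induce the same orientation. By \eqref{eq:theta}, $\theta_{k+1}-\theta_k=o(1)$. Lemma \ref{lem:annulus} therefore extends these homeomorphisms, for large $k$, to a continuous family $(\theta_\tau,\xi_\tau)$ with $\theta_\tau-\theta_{\lfloor\tau\rfloor}=o(1)$.

It remains to check slowness. Let $x,x'\in\tilde N$ be at distance at most one, with coordinates $(p,\tau)$ and $(p',\tau')$. Put $k=\lfloor\tau\rfloor$. The point $x$ lies on the orbit segment of $\varphi$ between $\zeta^{-k-1}p$ and $\zeta^{-k}p$, and similarly for $x'$. By (a) and the compactness of $N$, the difference $\sigma(x)-\sigma(x')$ is bounded. Hence $\tau-\tau'$ is bounded. So $\zeta^{-k}p$ and $\zeta^{-k}p'$ are a bounded distance apart in $\tilde N$, and by (d) also in $\lambda_k$. Using \eqref{eq:theta}, we conclude that $\theta(x)$, $\theta_k(p)$, $\theta_k(p')$ and $\theta(x')$ agree up to $o(1)$.
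\end{proof}

\subsection{Collapsing the exterior}
We now construct the slow map to which Lemma \ref{lem:cylinder} will be applied.

\begin{prop}\label{prop:collapse}
Let $E$ be the exterior of a nonempty link of periodic orbits. The action of $\Homeo_0(N)$ extends to the mapping cylinder of the quotient map $N\to N/E$, fixing $N/E$ pointwise.
\end{prop}

\begin{proof}
\noindent{\bf Step 1: coordinates.} For each component of the link, consider the cover $(\tilde N\times\bR)/\langle\gamma\rangle$ of the interior of $\Omega$. It is identified with $L\times\bR$ by $[x,t]\mapsto(x,s)$. Put $r=s-\tau(x)$. Then $(\theta,\xi,r,s)$ are global coordinates on this cover, with values in $S^1\times\bR^3$. The sign of $r$ is the sign of $t-t_0$.

Let $\bar\Omega$ be the disjoint union of these covers, one for each component. The covering map $\bar\Omega\to\Omega$ preserves $s$. It is injective on $\{r=0\}$, because $\langle\gamma\rangle$ is the full stabilizer of $t_0$ and the annular leaves are distinct.

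In the interior of $\Omega$, or in $\bar\Omega$, call two points \emph{adjacent} if they have the form $[x,t]$ and $[x',t]$ with $d(x,x')\leq1$. The points adjacent to a compact set form a compact set. Each element of $\Homeo_0(N)$ moves every point by a bounded number of adjacent steps. So to prove that a map is slow, it suffices to compare its values at adjacent points.

\medskip\noindent{\bf Step 2: a common scale.} Define functions on $\bar\Omega$ by
\[
m_1=|s|,\qquad m_2=\max(|s|,|\xi|,|r|),\qquad m_3=\max(m_2,1/|r|).
\]
The function $m_1$ comes from a proper function on the interior of $\Omega$. The function $m_2$ is proper on $\bar\Omega$, and $m_3$ is proper on $\bar\Omega\setminus\{r=0\}$. Adjacency preserves the sign of $r$. So we can choose inductively $C_0=0$ and $C_{i+1}\geq C_i+1$ with the following properties.
\begin{enumerate}
\item[(i)] If $m_j\leq C_i$ at a point, then $m_j\leq C_{i+1}$ at all adjacent points, for $j=1,2,3$.
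\item[(ii)] The covering map is injective on $\{|s|\leq C_i,\ |\xi|\leq C_i,\ |r|\leq1/C_{i+1}\}$.
\end{enumerate}
For (ii) we use that a local homeomorphism which is injective on a compact set is injective near that set.

Let $b$ be the piecewise linear homeomorphism of $[0,\infty)$ with $b(C_i)=i$. Put $b_j=b\circ m_j$, with $b_3=\infty$ on $\{r=0\}$. By (i), each $b_j$ changes by at most $2$ between adjacent points where it is finite.

\medskip\noindent{\bf Step 3: the solid tori.} Put $s_0=C_5$. For $s\geq s_0$ define
\[
u_1=\sign(\xi)\Bigl(\frac{b_2}{b_1}-1\Bigr),\qquad u_2=\sign(r)\,\frac{3b_1}{b_3},
\]
and let $\bar V=\{s\geq s_0,\ b_2\leq2b_1,\ b_3\geq3b_1\}$. Wherever $b_3>b_2$ and $s\geq1$, we have $m_3=1/|r|$, $|r|<1$ and $m_2=\max(s,|\xi|)$. It follows that
\[
\bar V=\{s\geq s_0,\ \ b(|\xi|)\leq2b(s),\ \ b(1/|r|)\geq3b(s)\}.
\]
For fixed $s$, this is a union of solid tori of the form $S^1\times[-\rho,\rho]\times[-\eta,\eta]$. On each, $u_2$ is a strictly increasing function of $r$ and $u_1$ is a nondecreasing function of $\xi$. Both run from $-1$ to $1$. Put
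\[
u_1'=\Bigl(1-\frac1s\Bigr)u_1+\frac{\xi}{s\rho}.
\]
This is strictly increasing in $\xi$, runs from $-1$ to $1$, and differs from $u_1$ by at most $2/s$. So $(\theta,u_1',u_2)$ identifies each solid torus with $S^1\times[-1,1]^2$.

By (ii), the larger sets $\{b(|\xi|)\leq2b(s)+1,\ b(1/|r|)\geq3b(s)-1\}$ embed in $N\times\{s\}$. We thus obtain a continuous family of embeddings
\[
e_s\colon\bigsqcup S^1\times[-1,1]^2\longrightarrow N\qquad(s\geq s_0),
\]
which extends to a continuous family of embeddings of a neighborhood. By the isotopy extension theorem of Edwards and Kirby \cite[Corollary 1.2]{EK}, there is an isotopy $\Psi_s$ of $N$ with $\Psi_{s_0}=\mathrm{id}$ and $e_s=\Psi_se_{s_0}$.

The core of each solid torus of $e_{s_0}$ is an essential simple closed curve in the annulus $\lambda$. It is therefore isotopic in $\lambda$ to the periodic orbit. The solid tori are tame, so after an ambient isotopy we may take the image of $e_{s_0}$ to be $V$. Let $u_0\colon N\to N/E=V/\partial V$ be the quotient map, and put $u(y,s)=u_0(\Psi_s^{-1}y)$. On the image of $\bar V$, the map $u$ is given by $(\theta,u_1',u_2)$. Elsewhere it takes the value of the base point.

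\medskip\noindent{\bf Step 4: $u$ is slow.} Let $\omega\in\bar V$, let $\omega'\in\bar\Omega$ be adjacent to it, and let $s(\omega)\to\infty$. Since $|r(\omega)|<1$, we have $\tau\to\infty$. So $\theta$ changes by $o(1)$ from $\omega$ to $\omega'$. By Step 2, the ratios $b_2/b_1$ and $b_1/b_3$ change by $O(1/b_1)$. The sign of $r$ does not change, so $u_2$ changes by $o(1)$.

The same holds for $u_1$ if the sign of $\xi$ does not change. If it does, then moving along a shortest path from $x$ to $x'$ gives a point $\omega''$, adjacent to both $\omega$ and $\omega'$, where $\xi=0$. At $\omega''$ we have
\[
b_3\geq3b_1(\omega)-2>2b_1(\omega)+2\geq b_2,
\]
and hence $b_2=b_1$. So $u_1=O(1/b_1)$ at both $\omega$ and $\omega'$.

Thus $(\theta,u_1,u_2)$ always changes by $o(1)$. In particular, if $\omega'\notin\bar V$, then the value of $(u_1,u_2)$ at $\omega$ is within $o(1)$ of the boundary of $[-1,1]^2$.

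Finally, take two adjacent points of $\Omega$ with large $s$. If they have adjacent lifts that both lie in $\bar V$, then their images under $u$ are within $o(1)$ of each other. Otherwise, each of the two either lies outside the image of $\bar V$, or has a lift in $\bar V$ adjacent to a point outside $\bar V$. In both cases its image is within $o(1)$ of the base point. So $u$ is slow, and Lemma \ref{lem:cylinder} finishes the proof.
\end{proof}

\subsection{Conclusion}
It remains to recognize the mapping cylinder inside a manifold.

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
Adding a collar does not change $W$, so we can write
\[
W=(N\times[0,1])\cup P\cup B^4.
\]
Here $P$ is attached along $V\times\{1\}$, and $B^4$ is attached along $(E\times\{1\})\cup V'=S^3$. The ball lies in the interior and has bicollared boundary. Hence there is a homeomorphism $W/B^4\cong W$ which is the identity on $N\times\{0\}$.

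The quotient $W/B^4$ is the union of two closed subsets: the mapping cylinder of $N\to N/E$, and $P/V'$. They meet in $N/E=V/\partial V$. Let $\Homeo_0(N)$ act on the first by Proposition \ref{prop:collapse}, and trivially on the second. This is an action on $W$ by homeomorphisms that extends the boundary action. It is continuous by \cite{Mann}, so it takes values in $\Homeo_0(W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The manifold $\partial X_0$ is the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and the exterior $E$ of the orbit of the origin is the figure-eight knot exterior. Fried--Goodman surgery on this orbit gives an Anosov flow with orientable weak foliations on each $\partial X_k$, for which the core of the surgery solid torus is a periodic orbit; see \cite{Fried,Yu}. These flows are $\bR$-covered \cite{Fenley1}, and $\partial X_k$ is hyperbolic for $|k|\geq5$ \cite{Thurston}.

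Take $V'$ to be a tubular neighborhood of the knot in $S^3$. The surgery is integral, so $V\cup V'=S^3$. For $P=B^4$, the manifold $B^4\cup_{V'}P$ is $X_k$. For $P=B^4\#X$ it is $X_k\#X$. This proves (1), since every finitely presented group is the fundamental group of a closed orientable $4$-manifold.

For (2), we use Minakawa's theorem that all flows as in (S) are almost equivalent; see \cite{DS} for a proof. So the complement of some link of periodic orbits in $N$ is homeomorphic to the complement of a link of periodic orbits in $\partial X_0$. After enlarging both links, we may assume that the second contains the orbit of the origin. Then the exterior $E$ of the first link embeds in $S^3$. The closed orientable $3$-manifold $V\cup V'$ bounds a compact orientable $4$-manifold $P$. Apply Theorem \ref{thm:anosov} to $P\#X$.
\end{proof}

\end{document}
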